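\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\End}{\operatorname{End}\nolimits}
\newcommand{\Ext}{\operatorname{Ext}\nolimits}
\newcommand{\Tor}{\operatorname{Tor}\nolimits}
\newcommand{\HH}{\operatorname{HH}\nolimits}
\newcommand{\Ho}{\operatorname{H}\nolimits}
\newcommand{\Spec}{\operatorname{Spec}\nolimits}
\newcommand{\Proj}{\operatorname{Proj}\nolimits}
\newcommand{\GL}{\operatorname{GL}\nolimits}
\newcommand{\val}{\operatorname{val}\nolimits}
\newcommand{\rrad}{\mathfrak{r}}
\renewcommand{\L}{\Lambda}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calH}{{\mathcal H}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
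\theoremstyle{definition}
\newtheorem{example}[lem]{Example}

\begin{document}

\title{The spectrum of the Hochschild cohomology ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\L$ be a finite dimensional algebra with separable semisimple
quotient. We prove that the Krull dimension of its Hochschild
cohomology ring is less than the Loewy length of $\L$, without
assuming finite generation. We then show that very little else
restricts the spectrum of this ring. Over a finitely generated field,
consider a reduced, recursively presented affine scheme with a map to
affine space which is a monomorphism on each connected component.
Every such scheme is the projective spectrum of the Hochschild
cohomology ring modulo nilpotence of a finite dimensional local
algebra. All affine varieties occur, and so does the Cantor set. We
determine which Stone spaces occur, and prove that finite generation
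modulo nilpotence is undecidable. Finite generation is also shown to
fail modulo the Gerstenhaber ideal generated by the nilpotent elements.
\end{abstract}

\maketitle

\section*{Introduction}
This paper asks which spaces can be the spectrum of the Hochschild
cohomology ring of a finite dimensional algebra. We prove that these
spaces always have finite dimension, and we give a construction which
realizes a very large class of schemes, noetherian or not.

Snashall and Solberg \cite{SS} defined the support variety of a module
over a finite dimensional algebra $\L$ as a closed subset of the
spectrum of $\HH^*(\L)$. They conjectured that $\HH^*(\L)/\calN$ is a
finitely generated algebra, where $\calN$ is the ideal generated by the
homogeneous nilpotent elements. This is true for selfinjective algebras
of finite representation type and for monomial algebras
\cite{GSS1,GSS2}. Buchweitz, Green, Snashall and Solberg \cite{BGSS}
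proved that for a Koszul algebra the image of $\HH^*(\L)$ in the Koszul
dual is the graded centre, and so reduced the conjecture for these
algebras to a question about centres. Xu \cite{X} then found a
counterexample, which Snashall \cite{Sn} extended to all
characteristics by computing such a centre. Wang and Zhou \cite{WZ}
have recently shown that its trivial extension is a symmetric
counterexample. In the examples of Xu and Snashall, $\HH^*(\L)/\calN$
is still a subring of a polynomial ring in two variables. One could
therefore hope that the geometric content of the conjecture survives,
so that support varieties have finite dimension and finitely many
components. We show that the first hope is justified and that the
second is not.

To state the results, let $k$ be the ground field and let $\rrad$ be
the radical of $\L$. The graded ring $\HH^*(\L)/\calN$ is commutative
and reduced, and we put
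\[X(\L)=\Proj\bigl(\HH^*(\L)/\calN\bigr).\]
Our first theorem is proved in Section \ref{section:1}. Its
separability hypothesis is satisfied if $k$ is perfect, or if $\L$ is
given by a quiver with relations.

\begin{TheoremA}
Suppose that $\L/\rrad$ is separable over $k$ and that $\rrad^\ell=0$.
Then any $\ell$ elements of $\HH^*(\L)/\calN$ are algebraically
dependent over $k$. In particular, this ring has Krull dimension at
most $\ell-1$.
\end{TheoremA}

The bound is sharp. Under noetherian hypotheses on cohomology,
inequalities of this kind are due to Bergh, Iyengar, Krause and
Oppermann \cite{BIKO}. We use their method of Koszul objects and ghost
maps, but apply it to bimodules, where these hypotheses can be avoided.

Now let $k$ be finitely generated over its prime field, so that one can
compute in $k$. An algebra is \emph{recursively presented} if it is
given by a finite or countable list of generators and a recursively
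enumerable set of relations. The ring $\HH^*(\L)/\calN$ is always of
this kind, because products in $\HH^*(\L)$ can be computed and the
nilpotent elements can be listed. The same then holds for the
coordinate ring of $X(\L)$, if $X(\L)$ is affine. Our main result goes
in the opposite direction.

\begin{TheoremB}
Let $k$ be finitely generated over its prime field, and let $Z$ be a
reduced, recursively presented, commutative $k$-algebra. Suppose that
some morphism $\Spec Z\to{\mathbb A}^n_k$ restricts to a monomorphism
on every connected component. Then there is a finite dimensional graded
local $k$-algebra $\L$ with an isomorphism of schemes
\[X(\L)\simeq\Spec Z.\]
\end{TheoremB}

The conjecture of Snashall and Solberg would have made $X(\L)$ a
projective variety. By Theorem B it can be any affine variety, or the
spectrum of any local ring of one. It can also be the Cantor set, in
which case $\HH^*(\L)$ has uncountably many minimal prime ideals. More
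precisely, a Stone space occurs if and only if its Boolean algebra is
recursively presented (Corollary \ref{cor:stone}). We also show that no
algorithm decides whether $\HH^*(\L)/\calN$ is finitely generated
(Corollary \ref{cor:undecidable}).

The proof of Theorem B has three parts. Section \ref{section:2} uses
the description of the cup product by comultiplication, as in
\cite{BGSS,Ng}, to reduce the problem to finding a finitely generated
free dg algebra whose cohomology has centre $Z$ up to nilpotents.
Section \ref{section:3} makes $Z$ central in degree zero, by means of
Higman's embedding theorem. The main difficulty is to make infinitely
many idempotents central in all degrees with finitely many generators.
In Section \ref{section:4} we encode them in the translates of four
idempotents under an automorphism, and pass to a mapping torus.

The two theorems do not give a full classification. We do not know
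whether $\Spec\overline{\mathbb Q}$ occurs over ${\mathbb Q}$, nor
whether the algebra in Theorem B can be chosen to be Koszul.

Examples are collected in Section \ref{section:5}. One of them is a
selfinjective Koszul counterexample to the conjecture of \cite{SS}
whose Koszul dual is noetherian. Another answers in the negative the
question of Hermann \cite{He} whether the conjecture becomes true when
$\calN$ is replaced by the Gerstenhaber ideal it generates.

Modules are right modules, differentials have degree $+1$, and $|x|$ is
the cohomological degree of $x$. Central means graded central.

\section{The dimension of the Hochschild cohomology ring}
\label{section:1}

In this section $\L$ is a finite dimensional algebra over an arbitrary
field $k$, such that $\L_0=\L/\rrad$ is separable and $\rrad^\ell=0$.
Write $E(\L)=\Ext^*_\L(\L_0,\L_0)$. By \cite{SS} the natural map
$\varphi\colon\HH^*(\L)\to E(\L)$ has nilpotent kernel and central
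image.

\begin{thm}\label{thm:dim}
Any $\ell$ elements of $\HH^*(\L)/\calN$ are algebraically dependent,
and the Krull dimension of $\HH^*(\L)/\calN$ is at most $\ell-1$.
\end{thm}
\begin{proof}
A finite strict chain of prime ideals remains strict in some finitely
generated subalgebra, so the second claim follows from the first.
Suppose that the first is false. Apply homogeneous Noether
normalization to a suitable finitely generated graded subalgebra, and
take squares. This gives a polynomial subring
$P=k[z_1,\ldots,z_\ell]$ of $\HH^*(\L)$, with $z_i$ homogeneous of even
degree $d_i>0$. The map $\varphi$ is injective on $P$.

Let $\Hom^*$ denote graded morphisms in the bounded derived category of
$\L$-bimodules. An element $z$ of $P$ gives two natural
transformations of this category, $z\otimes^{\mathbf L}_\L-$ and
$-\otimes^{\mathbf L}_\L z$. They make all the groups $\Hom^*(X,Y)$
into modules over $P\otimes_kP$, in such a way that composition is
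bilinear. The two transformations agree on the bimodule $\L$. Hence
the elements
\[\delta_i=z_i\otimes1-1\otimes z_i\]
annihilate $\Hom^*(\L,Y)$ for every $Y$.

Let $K$ be the graded field obtained by inverting all non-zero
homogeneous elements of $P$, and write $[X,Y]$ for the localization
$\Hom^*(X,Y)\otimes_{P\otimes P}(K\otimes K)$. Consider the bimodule
$G=\Hom_k(\L_0,\L_0)=\L_0^*\otimes_k\L_0$. Since
$\Hom^*(\L,G)=E(\L)$, we have
\[[\L,G]=E(\L)\otimes_PK\neq0.\]
By the K\"unneth formula, $\Hom^*(G,G)$ is the tensor product over $k$
of two graded $P$-modules, with one copy of $P$ acting on each factor.
Graded $K$-modules are free, so $[G,G]$ is free over $K\otimes K$.
Therefore $\delta_i$ acts injectively on
$[G,G]/(\delta_1,\ldots,\delta_{i-1})$.

Put $G_0=G$, and define $G_1,\ldots,G_\ell$ by triangles
\[G_{i-1}[-d_i]\xrightarrow{\delta_i}G_{i-1}\to G_i
\xrightarrow{\partial_i}G_{i-1}[1-d_i].\]
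By induction $[G,G_i]=[G,G]/(\delta_1,\ldots,\delta_i)$ and
$[G,\partial_i]=0$. The factors $\rrad^j/\rrad^{j+1}$ are semisimple
bimodules, so they are summands of finite sums of copies of $G$. If a
bimodule $X$ has a filtration with $m$ such factors, then $[X,-]$ kills
any composite of $m$ consecutive maps $\partial_i$. This follows by
induction on $m$ from the long exact sequences. In particular
$[\L,\partial_1\cdots\partial_\ell]=0$.

However, each $[\L,\partial_i]$ is surjective, because $\delta_i$
annihilates $[\L,G_{i-1}]$. Hence $[\L,G]=0$, a contradiction.
\end{proof}

The algebra $k[x_1,\ldots,x_n]/(x_1^2,\ldots,x_n^2)$ has Loewy length
$n+1$, and its Hochschild cohomology has Krull dimension $n$. So the
bound is sharp. The cohomology ring of a finite dimensional Hopf
algebra embeds in its Hochschild cohomology ring. Over a perfect field
it therefore satisfies the same bound, with no assumption of finite
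generation.

\section{Finite dimensional algebras from dg algebras}\label{section:2}

Here we attach to a dg algebra $D$ a finite dimensional algebra $\L$
such that $X(\L)$ is affine and is controlled by the centre of
$\Ho^*(D)$. The field $k$ is arbitrary, and $S=k[z_1,\ldots,z_n]$ is a
polynomial ring in degree zero. We call a dg $S$-algebra \emph{finite}
if its underlying graded algebra is a free associative $S$-algebra on
finitely many generators of degree at most zero.

We write $B$ and $\Omega$ for the bar and cobar constructions over $k$.
They are only applied to algebras and coalgebras with an additional
non-negative grading, called weight, whose weight zero part is $k$. In
this setting both preserve quasi-isomorphisms, and $\Omega BA\to A$ is
a quasi-isomorphism (see \cite[Chapter 2]{LV}).

\begin{lem}\label{lem:quadratic}
Let $D$ be a finite dg $S$-algebra. There is a quasi-isomorphism
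$F\to D$ from a finite dg $k$-algebra in which the differential of
every generator is a linear combination of products of at most two
generators.
\end{lem}
\begin{proof}
Give the $z_i$ weight one, and give the generators of $D$ positive
weights such that the differential strictly lowers weight. Let
$D^\natural$ be $D$ with zero differential.

The standard resolution of the unital dg algebra $D$ is the free
$k$-algebra on symbols $[m_1|\cdots|m_r]$ of degree
$\sum|m_i|-r+1$, where $r\geq1$ and the $m_i$ are monomials different
from $1$. With the usual signs, the differential of such a symbol is
\[\sum\pm[m_1|\cdots|m_i][m_{i+1}|\cdots|m_r]
+\sum\pm[\cdots|m_im_{i+1}|\cdots]+\sum\pm[\cdots|dm_i|\cdots].\]
Here the symbols are extended multilinearly, $[1]=1$, and a longer
symbol with an entry $1$ is zero. The map to $D$ sends $[m]$ to $m$ and
longer symbols to zero.

Let $F$ be the dg subalgebra generated by the finitely many symbols of
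total weight at most $N$. Filter $F$ and $D$ by weight. The associated
graded map is $\Omega(B_{\leq N}D^\natural)\to D^\natural$. Since
$\Tor^{D^\natural}(k,k)$ is finite dimensional, the inclusion
$B_{\leq N}D^\natural\subseteq BD^\natural$ is a quasi-isomorphism for
large $N$. Then so is $F\to D$.
\end{proof}

Let $k[u]$ be the free algebra on a generator $u$ of degree one, with
zero differential. Tensor products with $k[u]$ and $k[u^{\pm1}]$ follow
the sign rule, so that $u^2$ is central.

\begin{prop}\label{prop:transfer}
Let $D$ be a finite dg $S$-algebra. There exist a finite dimensional
graded local algebra $\L$ and an element $t$ in $\HH^2(\L)$ with the
following properties.
\begin{enumerate}
\item[(a)] There is an algebra homomorphism
\[\chi\colon\HH^*(\L)[t^{-1}]\to\Ho^*(D)\otimes k[u^{\pm1}]\]
of degree zero, with nilpotent kernel and central image.
\item[(b)] Every homogeneous element of positive degree in $\HH^*(\L)$
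has a power which is divisible by $t$.
\item[(c)] Let $Z$ be an $S$-subalgebra of $\Ho^0(D)$ which is central
in $\Ho^*(D)$ and satisfies $\Omega^1_{Z/S}=0$. Then $Z$ lies in the
image of $\chi$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $F$ as in Lemma \ref{lem:quadratic}. Adjoin to it generators
$x_1,x_2$ of degree $0$ and $y_1,y_2$ of degree $-1$, with $dy_i=x_i$,
and send them to zero in $D$. The conclusions of the lemma still hold.

For each generator $x$ of $F$ put $x'=x\otimes u^{1-|x|}$. Let $E$ be
the subalgebra of $F\otimes k[u]$ generated by $u$ and the $x'$. All
these generators have degree one. The element $dx'$ is a linear
combination of products of two of them, so $E$ is a dg subalgebra. The
exponent of $u$ defines a weight grading on $E$.

The underlying algebra $E^\natural$ is a skew polynomial ring in $u$
over the free algebra on the $x'$, with relations $ux'=\pm x'u$. It is
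Koszul of global dimension two. Thus $\Tor^{E^\natural}_i(k,k)$ is
finite dimensional, lies in degree $i$, and vanishes for $i>2$. It
follows that $BE$ has finite dimensional cohomology, concentrated in
degree zero. As $BE$ vanishes in negative degrees, $C=\Ho^0(BE)$ is a
subcoalgebra of $BE$, and $\Omega C\to E$ is a quasi-isomorphism. Put
$\L=C^*$. This is a finite dimensional algebra, graded by weight, with
$\L/\rrad=k$.

The normalized Hochschild complex of $\L$ with its cup product is the
algebra $\L\otimes\Omega C$ with differential $1\otimes d+[\omega,-]$,
where $\omega$ is the canonical element of $\rrad\otimes\rrad^*$. Given
a dg algebra map $\Omega C\to T$, the same formula defines a dg algebra
$\calC(T)=\L\otimes T$ (compare \cite{Ng}). The dg ideals
$\rrad^i\otimes T$ form a finite filtration whose factors are sums of
copies of $T$. Hence $\calC$ preserves quasi-isomorphisms, and
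$\Ho^*\calC(T)\to\Ho^*(T)$ has nilpotent kernel. In particular
$\HH^*(\L)=\Ho^*\calC(E)$, and the map to $\Ho^*(E)=E(\L)$ is
$\varphi$. Let $t$ be the class of $1\otimes u^2$.

(a) We have $E[u^{-2}]=F\otimes k[u^{\pm1}]$, and this maps
quasi-isomorphically to $T=D\otimes k[u^{\pm1}]$. So
$\HH^*(\L)[t^{-1}]=\Ho^*\calC(T)$, and we take for $\chi$ the
localization of $\varphi$.

(b) It suffices to treat an element $\eta$ of even degree. Since
$dy_i'=x_i'u$, the augmented dg algebra $E/uE$ has
$k\langle x_1',x_2'\rangle$ as a free factor. By the K\"unneth formula
the same is true of $\Ho^*(E/uE)$. In such a free product only the
scalars commute with both $x_1'$ and $x_2'$. Now the $x_i'$ are
cocycles of $E$, and $\varphi(\eta)$ is central in $\Ho^*(E)$. So
$\eta$ maps to zero in $\Ho^*(E/uE)$. The surjection
$\calC(E/u^2E)\to E/uE$ has nilpotent kernel, and therefore a power of
$\eta$ vanishes in $\Ho^*\calC(E/u^2E)$. This power is divisible by
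$t$, by the long exact sequence of
\[0\to\calC(E)[-2]\xrightarrow{u^2}\calC(E)\to\calC(E/u^2E)\to0.\]

(c) Let $H_i=\Ho^0(\calC(T)/\rrad^i\otimes T)$. These are $S$-algebras,
and $H_1=\Ho^0(T)$. Suppose that $Z$ lies in the image of $H_i$. Let
$\widetilde Z$ be its inverse image in $H_i$, and let $J$ be the kernel
of $\widetilde Z\to Z$. The connecting map
\[\partial\colon H_i\to M=(\rrad^i/\rrad^{i+1})\otimes\Ho^1(T)\]
is an $S$-linear derivation whose kernel is the image of $H_{i+1}$.
The algebra $\widetilde Z$ acts on $M$ through $Z$, and its left and
right actions agree. Hence $\partial J$ is a $Z$-submodule, and
$\partial$ induces an $S$-linear derivation $Z\to M/\partial J$. This
derivation is zero by hypothesis. So every element of $Z$ has a lift in
the kernel of $\partial$, and $Z$ lies in the image of $H_{i+1}$. The
claim follows by induction.
\end{proof}

\begin{cor}\label{cor:criterion}
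Let $D$ be a finite dg $S$-algebra, and let $Z$ be a reduced
$S$-subalgebra of $\Ho^0(D)$ with $\Omega^1_{Z/S}=0$. Assume that
\begin{enumerate}
\item[(i)] $Z$ is central in $\Ho^*(D)$;
\item[(ii)] if a homogeneous element $c$ of $\Ho^*(D)$ commutes with
$\Ho^0(D)$, then $c$ is nilpotent in case $|c|\neq0$, and $c-z$ is
nilpotent for some $z$ in $Z$ in case $|c|=0$.
\end{enumerate}
Then $X(\L)\simeq\Spec Z$ for the algebra $\L$ of Proposition
\ref{prop:transfer}.
\end{cor}
\begin{proof}
Let $A$ be the degree zero part of $\HH^*(\L)[t^{-1}]$. By (b) and (a),
$X(\L)$ is the spectrum of the reduced quotient of $\chi(A)$. By (c),
$\chi(A)$ contains $Z$. An element of $\chi(A)$ is a finite sum
$\sum_hc_h\otimes u^h$ with $c_h$ in $\Ho^{-h}(D)$. Each term is
central, since the algebra is bigraded. By (ii) the sum is an element
of $Z$ plus a nilpotent element.
\end{proof}

\section{Finitely presented algebras with a given central subalgebra}
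\label{section:3}

In this section $k$ is finitely generated over its prime field, $S$ is
as above, and $R$ is a recursively presented commutative $S$-algebra.
We embed $R$ in the centre of a finitely presented $S$-algebra, keeping
track of an automorphism and of a module. Embedding theorems of this
type are due to Belyaev \cite{Be} for algebras, and to Ould Houcine
\cite{OH} for groups with prescribed centre. We derive the version we
need from Higman's theorem \cite{Hi}: a finitely generated, recursively
presented group is a subgroup of a finitely presented group.

A \emph{representation} of an $S$-algebra will mean a right action by
$R$-linear maps on a free $R$-module of countably infinite rank, such
that the two actions of $S$ agree. Automorphisms are $S$-linear, and
all are denoted by $\sigma$.

\begin{lem}\label{lem:higman}
Let $A$ be a finitely generated, recursively presented $S$-algebra with
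an automorphism. There are a finitely presented $S$-algebra $A^+$ with
an automorphism, and an equivariant homomorphism $A\to A^+$, along
which every representation of $A$ extends.
\end{lem}
\begin{proof}
Let $x_1,\ldots,x_m$ generate $A$. Choose a finitely generated subring
$k_0$ of $k$ with field of fractions $k$, and let $A_0$ be the free
algebra on the $x_i$ over $k_0[z_1,\ldots,z_n]$. After enlarging $k_0$,
we may assume that the image of $A_0$ in $A$ is stable under
$\sigma^{\pm1}$.

Let $g_1,\ldots,g_q$ be the elementary matrices $e_{ij}(a)$ in
$\GL_3(A_0)$, where $a$ runs through a finite set of ring generators of
$A_0$ containing $1$. For distinct $i,j,l$ we have
$e_{ij}(a+b)=e_{ij}(a)e_{ij}(b)$ and
$e_{il}(ab)=[e_{ij}(a),e_{jl}(b)]$. So every elementary matrix over
$A_0$ is a word in the $g_s$. Let $\Gamma$ be the subgroup of
$\GL_3(A)$ generated by the images $\gamma_s$ of the $g_s$. It is
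recursively presented and stable under $\sigma^{\pm1}$. Embed
$\Gamma\rtimes_\sigma\Z$ in a finitely presented group $G$.

Define $A^+$ by adjoining to the group algebra $SG$ the $x_i$ and the
entries of a $3\times1$ matrix $\iota$ and a $1\times3$ matrix $\pi$,
subject to
\[\iota\pi=1,\qquad\iota\gamma_s=g_s\iota\quad(s=1,\ldots,q).\]
If a word in the $\gamma_s$ is trivial in $G$, these relations make the
same word in the $g_s$ trivial in $\GL_3(A^+)$. Apply this to a word
for $e_{12}(r)$, where $r$ in $A_0$ vanishes in $A$. It follows that
$r$ vanishes in $A^+$. Every relation of $A$ has a non-zero scalar
multiple in $A_0$, so we obtain a homomorphism $A\to A^+$. Moreover the
second relation holds for all elements of $\Gamma$. Hence $\sigma$
extends to an automorphism of $A^+$ which fixes $\iota$ and $\pi$ and
is inner on $G$.

Let $V$ be a representation of $A$. Then $\Gamma$ acts on $V^3$. The
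induced module $V^3\otimes_{R\Gamma}RG$ is $R$-free of countably
infinite rank, and we identify it with $V$. This gives an action of $G$
on $V$. Let $\iota\colon V^3\to V$ be the canonical inclusion and let
$\pi$ be an $R$-linear retraction. The relations of $A^+$ are then
satisfied.
\end{proof}

\begin{prop}\label{prop:central}
Let $\sigma$ be an automorphism of $R$ such that $\sigma^{\pm1}$ are
computable on the generators. There are a finitely presented
$S$-algebra $W$ with an automorphism, an equivariant embedding of $R$
in the centre of $W$, and a representation of $W$ in which each $r$ in
$R$ acts as the scalar $r$.
\end{prop}
\begin{proof}
Let $r_0,r_1,\ldots$ be the generators of $R$. Let $A$ be the
$S$-algebra on generators $p,q,a,b^{\pm1}$ whose relations say that
\[\sigma^j(r_i)\mapsto pa^ib^jq\qquad(i\geq0,\ j\in\Z)\]
defines a homomorphism $R\to A$. It is recursively presented. The
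substitution $q\mapsto bq$ is an automorphism of $A$ for which this
homomorphism is equivariant.

Let $V$ be $R$-free of countably infinite rank, and identify it with a
direct sum of copies $V_{ij}$ of itself. Let $p$ map $V$ identically to
$V_{00}$, let $a$ and $b$ raise the first and the second index, and let
$q$ map $V_{ij}$ to $V$ by the scalar $\sigma^j(r_i)$. This is a
representation of $A$ in which $R$ acts by scalars. Extend it to
$U=A^+$.

Let $A'$ be the quotient of $U\otimes_SU$ by the relations
$r\otimes1=1\otimes r$ for $r$ in $R$. It is finitely generated and
recursively presented, has the automorphism $\sigma\otimes\sigma$, and
acts on $V\otimes_RV$. Extend this action to $K=(A')^+$. There are two
homomorphisms $U\to K$, and they agree on $R$.

Take two copies $K_{12}$ and $K_{23}$ of $K$. Denote the maps from $U$
to the first by $f_1,f_2$, and those to the second by $f_2',f_3$. Let
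$W$ be the coproduct of $K_{12}$ and $K_{23}$ over $S$ modulo the
relations
\[f_2=f_2',\qquad[K_{12},f_3(U)]=0,\qquad[f_1(U),K_{23}]=0.\]
It suffices to impose these on generators, so $W$ is finitely
presented. It inherits an automorphism, and it acts on
$V\otimes_RV\otimes_RV$. The maps $f_1,f_2,f_3$ agree on $R$. Their
common image commutes with $K_{12}$ and with $K_{23}$, so it is
central. It acts by scalars, and hence $R\to W$ is injective.
\end{proof}

\section{Realizing schemes by Hochschild cohomology}\label{section:4}

We now prove Theorem B by constructing a dg algebra to which Corollary
\ref{cor:criterion} applies. Let $k$ and $Z$ be as in that theorem, and
let $S\to Z$ correspond to the given morphism.

For a Stone space $Y$ write $C(Y)$ for the algebra of locally constant
functions $Y\to k$. Choose a computable list $e_0,e_1,\ldots$ of all
the idempotents of $Z$, with repetitions allowed. It defines a
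homomorphism $C(Y)\to Z$, where from now on $Y=\{0,1\}^{\mathbb N}$.
The non-empty fibres of $\Spec Z\to Y$ are the connected components.
Localizing at the points of $Y$, we see that our hypothesis means
\begin{equation}\label{eq:epi}
Z\otimes_{S\otimes C(Y)}Z=Z.
\end{equation}
Since derivations into $Z$-modules kill idempotents, this gives
$\Omega^1_{Z/S}=0$.

The first step is to encode the points of $Y$ by Toeplitz sequences, a
familiar device in symbolic dynamics. Let $\val$ be the valuation on
the $2$-adic integers $\Z_2$, and let $I=\{0,1\}^2$. Let $\Sigma$ be
the closed subset of $Y\times\Z_2\times I^\Z$ consisting of the triples
$(y,a,x)$ such that
\[x_j=(m\bmod2,\ y_m)\qquad\text{whenever }\val(a+j)=m<\infty.\]
It maps onto $Y$. The shift $(y,a,(x_j))\mapsto(y,a+1,(x_{j+1}))$
induces an automorphism $\sigma$ of $C(\Sigma)$, and hence of
\[R=Z\otimes_{C(Y)}C(\Sigma).\]
For $\alpha$ in $I$ let $b_{j,\alpha}$ be the characteristic function
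of the set where $x_j=\alpha$. Then
$\sigma(b_{j,\alpha})=b_{j+1,\alpha}$.

\begin{lem}\label{lem:shift}
Let $L$ be a half-line in $\Z$.
\begin{enumerate}
\item[(a)] The subalgebra of $C(\Sigma)$ generated by the
$b_{j,\alpha}$ with $j$ in $L$ contains $C(Y)$.
\item[(b)] For $s\neq0$, the elements $b_{j,\alpha}-b_{j-s,\alpha}$
with $j$ in $L$ generate the unit ideal of $C(\Sigma)$.
\item[(c)] The algebra $R$ is reduced, and its ring of
$\sigma$-invariants is $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
The restriction of $x$ to $L$ determines $a$. Indeed, if
$\val(a-a')=m<\infty$, choose $j$ in $L$ with $\val(a+j)=m+1$. Then
$\val(a'+j)=m$, so the $j$-th letters differ. It also determines $y$,
since $\val(a+j)$ takes every finite value on $L$. By compactness this
proves (a). It also shows that the functions in (b) have no common
zero, which proves (b).

By the same argument, a function $f$ in $C(\Sigma)$ depends only on the
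$x_j$ with $|j|\leq r$, for some $r$. Suppose that $f$ is invariant,
and consider two points $(y,a,x)$ and $(y,a',x')$. Shift the first so
that $\val(a+j)<N$ for $|j|\leq r$, for some finite $N$. Then shift the
second so that $a'\equiv a$ modulo $2^N$. Now $x_j=x_j'$ for
$|j|\leq r$, so $f$ takes the same value at both points. Thus
\[0\to C(Y)\to C(\Sigma)\xrightarrow{1-\sigma}C(\Sigma)\]
is exact. All $C(Y)$-modules are flat, so $R^\sigma=Z$. Finally, $R$ is
a directed union of finite products of direct factors of $Z$, and is
therefore reduced.
\end{proof}

The definition of $\Sigma$ gives a recursive presentation of $R$ for
which $\sigma^{\pm1}$ are computable. Let $W$ be the algebra provided
by Proposition \ref{prop:central}.

A finite presentation of $W$ determines a finite dg $S$-algebra $A$
with $\Ho^0(A)=W$. It has a generator of degree $0$ for each generator
of $W$, and one of degree $-1$ for each relation. For any dg
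$S$-algebra $T$, every $S$-algebra map $W\to\Ho^0(T)$ lifts to a map
$A\to T$. There is no reason for $R$ to be central in $\Ho^*(A)$. The
next lemma supplies a substitute.

\begin{lem}\label{lem:lift}
There is an endomorphism $\Phi$ of the dg $S$-algebra $A$ such that
$\Ho^0(\Phi)=\sigma$, and the image of $\Ho^*(\Phi)$ commutes with the
four idempotents $b_{1,\alpha}$.
\end{lem}
\begin{proof}
Let $A_\alpha$ be the dg algebra of a finite presentation of
$Wb_{0,\alpha}$, and put $A'=\prod_\alpha A_\alpha$. Then
$\Ho^0(A')=W$, and the $b_{0,\alpha}$ are central in $\Ho^*(A')$. Lift
the identity of $W$ to a map $A\to A'$.

Idempotents split in the derived category of $A$. So the
$b_{1,\alpha}$ give a decomposition $A\simeq\bigoplus_\alpha P_\alpha$,
with cofibrant dg modules $P_\alpha$. The dg endomorphism algebra
$A''=\End_A(\bigoplus_\alpha P_\alpha)$ is isomorphic to $A$ in the
homotopy category of dg $S$-algebras. Under this isomorphism
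$\Ho^0\End_A(P_\alpha)=Wb_{1,\alpha}$. Lift
$\sigma\colon Wb_{0,\alpha}\to Wb_{1,\alpha}$ to a map
$A_\alpha\to\End_A(P_\alpha)$. Together these give a map $A'\to A''$.

Since $A$ is cofibrant, the composite $A\to A'\to A''\simeq A$ is
represented by an endomorphism $\Phi$. The map $\Ho^*(\Phi)$ factors
through $\Ho^*(A')$, which proves the claim.
\end{proof}

\begin{prop}\label{prop:torus}
There is a finite dg $S$-algebra $T$ with an additional $\Z$-grading,
called the $\tau$-degree, such that
\[\Ho^*(T)=\bigoplus_{s\in\Z}\calH\tau^s.\]
Here $\calH$ is the part of $\tau$-degree zero, and $\tau$ is a unit of
$\Ho^0(T)$ of $\tau$-degree one. Moreover
\begin{enumerate}
\item[(a)] $\calH^0=W$, and $\tau^{-1}c\tau=\sigma(c)$ for $c$ in $W$;
\item[(b)] each element of $\calH$ commutes with all $b_{j,\alpha}$
for $j\ll0$;
\item[(c)] the idempotents of $Z$ are central in $\Ho^*(T)$.
\end{enumerate}
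\end{prop}
\begin{proof}
Let $\tau A$ be the bimodule which is free on $\tau$ as a right module,
with $a\tau=\tau\Phi(a)$. The free algebra $A$ has a standard two-term
bimodule resolution. Base change along $\Phi$ gives a semifree
resolution of $\tau A$, generated by $\tau$ and by one element of
degree $|x|-1$ for each generator $x$ of $A$. Its tensor algebra $T'$
over $A$ is a finite dg $S$-algebra, and it is quasi-isomorphic to
$\bigoplus_{s\geq0}\tau^sA$. The powers of $\tau$ form a right
denominator set in $\Ho^*(T')=\bigoplus_{s\geq0}\tau^s\Ho^*(A)$.

Let $T$ be the derived localization of $T'$ at $\tau$. It is obtained
by adjoining generators $\tau',h_1,h_2,h_3$ of degrees $0,-1,-1,-2$,
with
\[dh_1=\tau\tau'-1,\qquad dh_2=\tau'\tau-1,\qquad
dh_3=h_1\tau-\tau h_2\]
(see \cite[3.7]{Dr}). So $T$ is finite, and the tensor degree on $T'$
extends to a $\Z$-grading of $T$. Derived localization at a denominator
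set of the cohomology ring induces the Ore localization on cohomology
\cite[Section 5]{BCL}. Thus $\Ho^*(T)$ has the stated form, and
\[\calH=\bigcup_{m\geq0}\tau^m\Ho^*(A)\tau^{-m}\]
is the direct limit of copies of $\Ho^*(A)$ along $\Ho^*(\Phi)$.

As $\Ho^0(\Phi)=\sigma$ is bijective, (a) follows. For $c$ in
$\Ho^*(A)$ we have $c=\tau\Phi(c)\tau^{-1}$ in $\calH$, so $c$ commutes
with the $b_{0,\alpha}$ by Lemma \ref{lem:lift}. Hence the $m$-th term
of the union commutes with the $b_{-m,\alpha}$. The union is
increasing, and this gives (b). An idempotent of $Z$ commutes with
$\tau$ by (a), and with $\calH$ by (b) and Lemma \ref{lem:shift}(a).
\end{proof}

The centre of $\Ho^*(T)$ may be too large, and we cut it down by
adjoining two more variables. Represent $b_{0,\alpha}$ and
$\tau^{\pm1}$ by homogeneous cocycles. Let $\nu$ be the endomorphism of
the bimodule $T\otimes_ST$ given by
\[\nu(1\otimes1)=\sum_\alpha b_{0,\alpha}\tau^{-1}\otimes\tau
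b_{0,\alpha}.\]
For $\beta$ in $I^m$ put
$b_\beta=b_{0,\beta_0}\cdots b_{m-1,\beta_{m-1}}$. These are orthogonal
idempotents of $R$ with sum $1$, and in cohomology
\begin{equation}\label{eq:nu}
\nu^m(1\otimes1)=\sum_{\beta\in I^m}b_\beta\tau^{-m}\otimes\tau^m
b_\beta.
\end{equation}
Let $M$ be the cone of $1-\nu$, and let $w$ be the image of
$1\otimes1$ in $M$. Define $D$ to be the tensor algebra of $M\oplus M$
over $T$. It is a finite dg $S$-algebra, and we write $w_1,w_2$ for the
two copies of $w$. As a bimodule, $D$ has one summand $M^{\otimes_Tr}$
for each word of length $r$ in $w_1,w_2$. In particular
$Z\subseteq R\subseteq W\subseteq\Ho^0(D)$.

By the \emph{fibres} of a complex of $S$-modules we mean its derived
tensor products with the residue fields $\kappa$ at the prime ideals of
$S$. Since $S$ is noetherian, a complex with acyclic fibres is acyclic
\cite[Lemma 2.12]{Ne}. It follows that a homogeneous element of
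$\Ho^*(T)$ which vanishes in every fibre is nilpotent. To see this,
apply the statement to the telescope of multiplication by that element.

\begin{lem}\label{lem:i}
The algebra $Z$ is central in $\Ho^*(D)$.
\end{lem}
\begin{proof}
The algebra $S$ is central. By \eqref{eq:epi} it is enough to show that
$e\Ho^*(M^{\otimes r})(1-e)=0$ for every idempotent $e$ of $Z$ and all
$r\geq0$. This group is the cohomology of a summand of $M^{\otimes r}$
in the derived category of $S$. So it vanishes if and only if the
corresponding group vanishes in every fibre. Denote passage to a fibre
by a bar.

The case $r=0$ is Proposition \ref{prop:torus}(c). For $r>0$, the
complex $\overline M^{\otimes r}$ is the cone of $1-\nu$ on
$\overline T\otimes_\kappa\overline M^{\otimes(r-1)}$. By induction,
the relevant summand of the cohomology of this tensor product is
\[\Ho^*(\overline T)e\otimes_\kappa
(1-e)\Ho^*(\overline M^{\otimes(r-1)}).\]
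By Lemma \ref{lem:shift}(a), for large $m$ the idempotent $e$ is a sum
of some of the $b_\beta$ with $\beta$ in $I^m$. Then $\nu^m$ vanishes
on this summand by \eqref{eq:nu}. So $1-\nu$ is bijective on it, and
the claim follows.
\end{proof}

\begin{lem}\label{lem:ii}
Condition \emph{(ii)} of Corollary \ref{cor:criterion} holds for $D$
and $Z$.
\end{lem}
\begin{proof}
Let $c$ be a homogeneous element of $\Ho^*(D)$ which commutes with
$\Ho^0(D)$.

We first show that $c$ lies in $\Ho^*(T)$. Let $c'$ be its component at
a word ending in $w_2$. From $w_1c=cw_1$ we get $w_1c'=0$. Since
$\sum_\alpha b_{0,\alpha}\tau^{-1}\tau b_{0,\alpha}=1$ in $\Ho^0(T)$,
there is a bimodule map $M\to T$ with $w\mapsto1$. So left
multiplication by $w_1$ is split injective, and $c'=0$. Words ending in
$w_1$ are treated in the same way.

Next write $c=\sum_sc_s\tau^s$ with $c_s$ in $\calH$. As $c$ commutes
with the $b_{j,\alpha}$, Proposition \ref{prop:torus} gives
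$c_s(b_{j,\alpha}-b_{j-s,\alpha})=0$ for $j\ll0$. By Lemma
\ref{lem:shift}(b), $c_s=0$ for $s\neq0$. Thus $c$ lies in $\calH$.

The equation $cw=wc$ says that $\xi=c\otimes1-1\otimes c$ equals
$(1-\nu)\zeta$ for some $\zeta$ in $\Ho^*(T\otimes_ST)$. Grade this
group by the $\tau$-degree of the first factor. Then $\xi$ has degree
$0$ and $\nu$ has degree $-1$. Comparing components, we find that the
component of $\zeta$ in degree $-m$ is $\nu^m\xi$ for all $m\geq0$.
Hence $\nu^m\xi=0$ for some $m$. Use \eqref{eq:nu}, multiply by
$b_\beta$, and cancel the units $\tau^{\pm m}$. This gives
\begin{equation}\label{eq:scalar}
cb_\beta\otimes b_\beta=b_\beta\otimes cb_\beta
\qquad\text{for all }\beta\text{ in }I^m.
\end{equation}
In a fibre this is an equation in a tensor product of vector spaces,
and it forces $cb_\beta$ to be a scalar multiple of $b_\beta$. If
$|c|\neq0$, then $c$ vanishes in every fibre, so it is nilpotent.

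Finally let $|c|=0$. Then $c$ lies in $W$, and \eqref{eq:scalar} holds
in $W\otimes_SW$. Let $V$ be the representation from Proposition
\ref{prop:central}. For an $R$-linear endomorphism $f$ of $V$, apply
$a\otimes a'\mapsto afa'$ to \eqref{eq:scalar} and sum over $\beta$.
This shows that $c$ commutes with $f$. Hence $c$ acts on $V$ as a
scalar $r$ in $R$.

By \eqref{eq:epi} and base change, $R\otimes_{S\otimes C(\Sigma)}R=R$.
The equation $r\otimes1=1\otimes r$ therefore holds already over
$S\otimes C'$, for some finite dimensional subalgebra $C'$ of
$C(\Sigma)$ containing the $b_\beta$. Together with \eqref{eq:scalar}
this gives
\[(c-r)\varepsilon\otimes\varepsilon
=\varepsilon\otimes(c-r)\varepsilon\]
in $W\otimes_SW$, for each primitive idempotent $\varepsilon$ of $C'$.
So in $W\otimes_S\kappa$ we have
$(c-r)\varepsilon=\lambda\varepsilon$ for some $\lambda$ in $\kappa$.
The left hand side acts as zero on $V\otimes_S\kappa$, which is free
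over $R\otimes_S\kappa$. Hence $\lambda\varepsilon=0$. Thus $c-r$
vanishes in every fibre, and is nilpotent.

Since $c$ commutes with $\tau$, we have
$\sigma(r)-r=(c-r)-\sigma(c-r)$. This is a difference of central
nilpotent elements of $W$, and it lies in $R$. By Lemma
\ref{lem:shift}(c) it is zero, and $r$ lies in $Z$.
\end{proof}

Lemmas \ref{lem:i} and \ref{lem:ii} verify the hypotheses of Corollary
\ref{cor:criterion}. We have thus proved Theorem B.

\begin{thm}\label{thm:real}
For $k$ and $Z$ as above, there is a finite dimensional graded local
$k$-algebra $\L$ with $X(\L)\simeq\Spec Z$.\qed
\end{thm}

\begin{cor}\label{cor:stone}
A Stone space is homeomorphic to $X(\L)$ for some finite dimensional
$k$-algebra $\L$ if and only if its Boolean algebra of open and closed
subsets is recursively presented.
\end{cor}
\begin{proof}
If the Boolean algebra is recursively presented, apply Theorem
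\ref{thm:real} to the algebra of locally constant functions, with
$n=0$.

Conversely, suppose that $X(\L)$ is quasi-compact, and cover it by the
standard open sets of finitely many homogeneous elements $f_i$. An open
and closed subset is given by idempotents of degree zero in the rings
$(\HH^*(\L)/\calN)[f_i^{-1}]$ which agree on the overlaps. Equality in
these rings and in those of the overlaps is recursively enumerable. So
we can list these families of idempotents, and also the Boolean
relations between them.
\end{proof}

Undecidability results for cohomology algebras go back to Anick
\cite{An}. Proposition \ref{prop:transfer} yields one for the
conjecture of Snashall and Solberg.

\begin{cor}\label{cor:undecidable}
No algorithm decides, from the structure constants of a finite
dimensional local $k$-algebra $\L$, whether $\HH^*(\L)/\calN$ is
finitely generated.
\end{cor}
\begin{proof}
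Fix a finitely presented group $G$ with unsolvable word problem. For a
word $g$, let $W_g$ be obtained from $kG$ by adjoining $a$ and $b$ with
$a(g-1)b=1$. If $g=1$ in $G$, then $W_g=0$. Otherwise $g-1$ has
infinite rank on a countably infinite sum of regular representations.
The action then extends to $W_g$, so $W_g\neq0$.

Let $S=k[z]$, let $D$ be the dg algebra of the given presentation of
$S\otimes W_g$, and form $\L$ as in Proposition \ref{prop:transfer}.
The weights needed in Section \ref{section:2} are explicitly bounded,
so $\L$ can be computed from $g$ by linear algebra.

If $g=1$, then $t$ is nilpotent and $\HH^*(\L)/\calN=k$. If $g\neq1$,
then $X(\L)$ is affine and its coordinate ring contains $k[z]$. So it
is not projective, and $\HH^*(\L)/\calN$ is not finitely generated.
\end{proof}

\section{Examples}\label{section:5}

\begin{example}
Let $k$ be finitely generated over its prime field. Theorem
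\ref{thm:real} applies to every reduced finitely generated commutative
algebra, and to its localization at any recursively enumerable
multiplicative set. So $X(\L)$ can be an affine space, the spectrum of
the local ring of a variety at a point, or a single point with residue
field $k(z_1,\ldots,z_n)$. In the last case $\HH^*(\L)$ has Krull
dimension one, and yet Theorem \ref{thm:dim} forces the Loewy length of
$\L$ to exceed $n$.
\end{example}

\begin{example}
Apply Theorem \ref{thm:real} to $Z=C(\{0,1\}^{\mathbb N})$ over a prime
field, and extend scalars. Over every field this gives a finite
dimensional local algebra $\L$ for which $X(\L)$ is the Cantor set. The
ring $\HH^*(\L)/\calN$ has $2^{\aleph_0}$ minimal prime ideals, so it
is not a subring of any commutative noetherian ring.

The trivial extension $\L\ltimes\L^*$ is local and symmetric, and there
is a surjective algebra homomorphism
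$\HH^*(\L\ltimes\L^*)\to\HH^*(\L)$ \cite{AGST}. Hence
$X(\L\ltimes\L^*)$ contains a closed Cantor set. So the spectrum can
fail to be noetherian even for local symmetric algebras.
\end{example}

\begin{example}
One motivation of \cite{BGSS} was to study the Koszul duals of
Artin--Schelter regular algebras by means of support varieties. We show
that finite generation can fail here even if the regular algebra is a
noetherian domain. This adapts the classical use of Hilbert's
fourteenth problem to produce enveloping algebras whose centre is not
finitely generated.

Let $k={\mathbb C}$. By Nagata \cite{Na} there is a finite dimensional
representation $V$ of a finite dimensional abelian Lie algebra
$\mathfrak g$ such that $\operatorname{Sym}(V)^{\mathfrak g}$ is not
finitely generated. Let $E$ be generated by $V\rtimes\mathfrak g$ and
an element $h$ commuting with it, with relations $xy-yx=h[x,y]$. This
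is a noetherian Artin--Schelter regular Koszul domain. Its Koszul dual
$\L$ is local and selfinjective. By \cite[Theorem 4.1]{BGSS},
$\HH^*(\L)/\calN$ is the graded centre of $E$. As $E$ is a domain, this
is the even part of the ordinary centre.

Give $V$ weight zero, and give $\mathfrak g$ and $h$ weight one. The
weight zero part of the graded centre is a quotient of it, and equals
the even part of $\operatorname{Sym}(V)^{\mathfrak g}$. Suppose that
this even part were finitely generated. The odd part is zero or
isomorphic to an ideal of the even part, so
$\operatorname{Sym}(V)^{\mathfrak g}$ would be finitely generated too.
Hence $\HH^*(\L)/\calN$ is not finitely generated.
\end{example}

\begin{example}
We answer Hermann's question by applying the one-point extension which
underlies Xu's example to an algebra whose brackets are all nilpotent.
Let $k={\mathbb C}$ and
\[Q=k\langle x,y\rangle/\bigl((x^2-yxy,\ y^2-xyx)+(x,y)^5\bigr).\]
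This is a local algebra of quaternion type, with basis
$1,x,y,xy,yx,xyx,yxy,xyxy$. As a bimodule it is periodic of period four
\cite{ES}. So $\HH^*(Q)/\calN=k[p]$ with $|p|=4$ \cite{GSS1}, and
multiplication by $p$ maps $\HH^i(Q)$ onto $\HH^{i+4}(Q)$.

A derivation $\theta$ of $Q$ preserves the radical, since the
characteristic is zero. The relations modulo $\rrad^3$ give
$\theta x\equiv ax$ and $\theta y\equiv by$ modulo $\rrad^2$, for some
scalars $a$ and $b$. The coefficients of $yxy$ in the first relation
and of $xyx$ in the second then give $2a=a+2b$ and $2b=b+2a$. Hence
$a=b=0$, and $\theta$ is nilpotent. It therefore acts nilpotently on
$\HH^4(Q)$.

Let $B=Q\otimes Q$. Then $\HH^*(B)$ is generated by two copies of
$\HH^*(Q)$, and $\HH^*(B)/\calN=k[p_1,p_2]$. We claim that every
Gerstenhaber bracket in $\HH^*(B)$ lies in $\calN$. Elements of odd
degree are nilpotent. So by the Leibniz rule it suffices to consider
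$[f,g]$ with $g$ even, and with $f$ odd and in one of the two copies.
The derivation $[f,-]$ of the even part preserves its nilradical,
because the characteristic is zero. It thus induces a derivation of
$k[p_1,p_2]$, which vanishes for degree reasons unless $|f|\equiv1$
modulo $4$. In that case $f=p_i^m\theta$ for a derivation $\theta$ of
the $i$-th factor, and $[f,g]\equiv p_i^m[\theta,g]$ modulo $\calN$.
Now $\theta$ acts nilpotently on the line spanned by $p_i$, and
trivially on the other variable. This proves the claim.

Let $\L$ be the one-point extension of $B$ by the module
$M=k\otimes Q$. Restriction of cochains is a homomorphism of
Gerstenhaber algebras $\HH^*(\L)\to\HH^*(B)$. By Happel's exact
sequence \cite{Ha}, its image in positive degrees is the kernel of
\[\HH^*(B)\to\Ext^*_B(M,M)=\Ext^*_Q(k,k)\otimes Q.\]
This map kills $p_2$ and sends $p_1$ to an element which is not
nilpotent. Hence the image of $\HH^*(\L)$ in $k[p_1,p_2]$ is
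\[k+p_2k[p_1,p_2],\]
which is not finitely generated. The kernel of
$\HH^*(\L)\to k[p_1,p_2]$ contains $\calN$ and all brackets. So the
quotient of $\HH^*(\L)$ by the Gerstenhaber ideal generated by $\calN$
is not finitely generated, even as a Gerstenhaber algebra.
\end{example}

\begin{thebibliography}{AGST}

\bibitem[An]{An} D. J. Anick, \emph{Diophantine equations, Hilbert
series, and undecidable spaces}, Ann. of Math. 122 (1985).

\bibitem[AGST]{AGST} I. Assem, M. A. Gatica, R. Schiffler and
R. Taillefer, \emph{Hochschild cohomology of relation extension
algebras}, J. Pure Appl. Algebra 220 (2016).

\bibitem[Be]{Be} V. Ya. Belyaev, \emph{Subrings of finitely presented
associative rings}, Algebra i Logika 17 (1978).

\bibitem[BIKO]{BIKO} P. A. Bergh, S. B. Iyengar, H. Krause and
S. Oppermann, \emph{Dimensions of triangulated categories via Koszul
objects}, Math. Z. 265 (2010).

\bibitem[BCL]{BCL} C. Braun, J. Chuang and A. Lazarev, \emph{Derived
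localisation of algebras and modules}, Adv. Math. 328 (2018).

\bibitem[BGSS]{BGSS} R.-O. Buchweitz, E. L. Green, N. Snashall and
\O. Solberg, \emph{Multiplicative structures for Koszul algebras},
Q. J. Math. 59 (2008).

\bibitem[Dr]{Dr} V. Drinfeld, \emph{DG quotients of DG categories},
J. Algebra 272 (2004).

\bibitem[ES]{ES} K. Erdmann and A. Skowro\'nski, \emph{The stable
Calabi--Yau dimension of tame symmetric algebras}, J. Math. Soc. Japan
58 (2006).

\bibitem[GSS1]{GSS1} E. L. Green, N. Snashall and \O. Solberg,
\emph{The Hochschild cohomology ring of a selfinjective algebra of
finite representation type}, Proc. Amer. Math. Soc. 131 (2003).

\bibitem[GSS2]{GSS2} E. L. Green, N. Snashall and \O. Solberg,
\emph{The Hochschild cohomology ring modulo nilpotence of a monomial
algebra}, J. Algebra Appl. 5 (2006).

\bibitem[Ha]{Ha} D. Happel, \emph{Hochschild cohomology of
finite-dimensional algebras}, Lecture Notes in Math. 1404, Springer,
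1989.

\bibitem[He]{He} R. Hermann, \emph{Monoidal categories and the
Gerstenhaber bracket in Hochschild cohomology}, Mem. Amer. Math. Soc.
243 (2016).

\bibitem[Hi]{Hi} G. Higman, \emph{Subgroups of finitely presented
groups}, Proc. Roy. Soc. London Ser. A 262 (1961).

\bibitem[LV]{LV} J.-L. Loday and B. Vallette, \emph{Algebraic operads},
Springer, 2012.

\bibitem[Na]{Na} M. Nagata, \emph{On the fourteenth problem of
Hilbert}, Proc. Internat. Congress Math. 1958, Cambridge Univ. Press,
1960.

\bibitem[Ne]{Ne} A. Neeman, \emph{The chromatic tower for $D(R)$},
Topology 31 (1992).

\bibitem[Ng]{Ng} C. Negron, \emph{The cup product on Hochschild
cohomology via twisting cochains and applications to Koszul rings},
J. Pure Appl. Algebra 221 (2017).

\bibitem[OH]{OH} A. Ould Houcine, \emph{Embeddings in finitely
presented groups which preserve the center}, J. Algebra 307 (2007).

\bibitem[Sn]{Sn} N. Snashall, \emph{Support varieties and the
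Hochschild cohomology ring modulo nilpotence}, Proceedings of the 41st
Symposium on Ring Theory and Representation Theory, 2009.

\bibitem[SS]{SS} N. Snashall and \O. Solberg, \emph{Support varieties
and Hochschild cohomology rings}, Proc. London Math. Soc. 88 (2004).

\bibitem[WZ]{WZ} K. Wang and G. Zhou, \emph{A symmetric counterexample
to the Snashall--Solberg conjecture}, arXiv:2608.17706.

\bibitem[X]{X} F. Xu, \emph{Hochschild and ordinary cohomology rings of
small categories}, Adv. Math. 219 (2008).

\end{thebibliography}

\end{document}
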